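\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\HL}{\mathrm{HL}}
\DeclareMathOperator{\End}{End}
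\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Tangencies with special subvarieties of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a complex subvariety $V$ of a Shimura variety of abelian type, we
consider the points $t$ at which $V$ is tangent to, but not contained
in, the smallest special subvariety through $t$. We prove that these
points are not Zariski dense in $V$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Sh=\Gamma\backslash X$ be a connected Shimura variety of abelian
type, with $\Gamma$ neat, and let $V\subset\Sh$ be an irreducible closed
subvariety over $\C$. For $t\in\Sh$, write $\langle t\rangle$ for the
smallest special subvariety containing $t$. If $x\in X$ lies over $t$
and has Mumford--Tate group $M$, then $\langle t\rangle$ is the image
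of $X_x=M(\R)^+x$, and we write $T_t\langle t\rangle$ for the image of
$T_xX_x$.

Special divisors can meet $V$ in a Zariski dense set, and the
Zilber--Pink conjecture puts no restriction on this. A tangency imposes
further conditions, so one expects the set
\[V_{tan}:=\left\{t\in V^{sm}\ \middle|\ T_tV\subset T_t\langle t\rangle
\text{ and }V\not\subset\langle t\rangle\right\}\]
to be small. We confirm this with no hypothesis on the dimension, the
field of definition, or the boundary of $V$.

\begin{thm}\label{thm:main}
The set $V_{tan}$ is not Zariski dense in $V$.
\end{thm}

For example, a non-special curve in a Hilbert or Picard modular surface
is tangent to special curves at only finitely many points
(Corollary~\ref{cor:curves}).

We deduce the theorem from a statement about Hodge classes. Let $A\to S$
be an abelian scheme over a smooth connected complex variety, let $\HH$
be the local system with fibers $H_1(A_t,\Z)$, and let $\WW$ be a
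sub-variation of rational Hodge structure of
$\EE_\Q$, where $\EE=\End(\HH)^{\otimes n}$. Write $W_t$ for the fiber of
$\WW$ at $t$, and
\[\theta_t:\Gr^0W_t\to\Gr^{-1}W_t\otimes T_t^*S\]
for the Higgs field on the graded pieces of the Hodge filtration. For
$v\in\Fil^0W_t$, let $\bar v$ be its image in $\Gr^0W_t$. We call a Hodge
class $\phi\in W_t$ \emph{persistent} if its flat continuation is a
Hodge class near $t$. We call it \emph{stationary} if
$\theta_t\bar\phi=0$, that is, if it remains a Hodge class to first order.

\begin{thm}\label{thm:hodge}
Let $\Sigma(\WW)$ be the set of $t\in S(\C)$ such that every Hodge class
in $W_t$ is stationary and some Hodge class in $W_t$ is not persistent.
Then $\Sigma(\WW)$ is not Zariski dense in $S$.
\end{thm}

Both theorems are proved in Section~\ref{s:proofs}.

\subsection{Two elliptic curves}
The mechanism is easiest to see for a non-special curve in $Y(1)^2$ with
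non-constant projections. (This discussion is only for orientation.)
Over a suitable cover $S$ of the curve we have two elliptic schemes, with
Hodge bundles $\omega_1$ and $\omega_2$. Put
$\LL=\omega_1\otimes\omega_2^{-1}$. At an algebraic point $t$, an isogeny
of degree $N$ between the two fibers and its dual give an integral vector
of length about $\sqrt N$ in the fiber of $\LL\oplus\LL^{-1}$. The curve
is tangent to the corresponding modular curve exactly when this vector is
killed by the Higgs field
\[\LL\oplus\LL^{-1}\to\omega_1^{-1}\otimes\omega_2^{-1}\otimes\Omega^1_S.\]
The kernel of this map is a line bundle of negative degree. Such a bundle
has short integral vectors only at points of small height, so
$h(t)\ll\log(2N)$. The isogeny theorem then shows that the degree of $t$
is at least a power of $N$, and a counting argument leaves finitely many
possibilities for $t$.

\subsection{Sketch of the general case}
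In general, a stationary class defines a point in the projectivized
kernel of $\theta$. We prove that the tautological line bundle is big on
the Zariski closure of any set of such points that dominates $S$. For an
integral stationary class $\phi$ at a point of degree $D$, this leads to
\[h(t)\ll\log\left(2D\|\phi\|\right)\]
outside a proper closed subset. In the other direction, the Hodge classes
at $t$ are spanned by classes of norm at most a power of $Dh(t)$. If all
of them are stationary, the two estimates combine to give large Galois
orbits.

The study of tangencies as unlikely intersections was proposed by
March\'e and Maurin \cite{MM}, who treated curves in $\mathbb G_m^2$.
Finiteness is known for sections of elliptic surfaces \cite{CDMZ,UU}, for
curves in abelian schemes and flat subgroup schemes \cite{Ott}, and for
curves in split semiabelian varieties \cite{BCO}. For powers of the modular
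curve the question belongs to Pila's Zilber--Pink conjecture with
derivatives, on which see \cite{Asl,Spe}. Ottolini \cite{Ott} also cites a
modular result in Ballini's thesis. We have not seen it, and so we make no
claim of novelty for curves in $Y(1)^2$. We know of no earlier result of
this kind for general Shimura varieties of abelian type, or for
subvarieties of arbitrary dimension.

Several ideas below are borrowed. The overall strategy is that of Pila
and Zannier, in the form used in \cite{HP}. When $\deg\LL\ne0$, the
logarithmic height bound above holds without any tangency, by Habegger
\cite{Hab}. The semi-negativity of kernels of Higgs fields goes back to
Griffiths; see \cite{Zuo}. The passage from Ax--Schanuel to
non-degeneracy and then to a height inequality follows \cite{Gao,DGH}.
Estimates for Hodge tensors derived from uniform forms of Faltings'
theorem occur in \cite{RY}, and we claim no priority for
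Proposition~\ref{prop:small}.

\subsection{Plan of the paper}
Section~\ref{s:reductions} reduces Theorem~\ref{thm:hodge} to a
convenient case over a number field. Section~\ref{s:kernel} contains the
functional transcendence and positivity results. Section~\ref{s:arith}
gives two estimates for Hodge classes on a single abelian variety, and
Section~\ref{s:heights} proves the height bound. We count points in
Section~\ref{s:proofs} and give applications in Section~\ref{s:examples}.

\section{Reduction to a number field}\label{s:reductions}
In this section, we put a hypothetical counterexample to
Theorem~\ref{thm:hodge} into a normal form. The formation of $\Sigma(\WW)$
commutes with smooth base change, so we may always shrink $S$ or pass to
a finite \'etale cover. By the theorem of the fixed part, a Hodge class is
persistent if and only if its monodromy orbit is finite.

\subsection{Conjugates of Hodge classes}\label{ss:conj}
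For a principally polarized abelian variety with first homology $H$, let
$Q$ be the form on $\End(H)^{\otimes n}$ induced by $\tr(ab^\dagger)$,
where $\dagger$ is the adjoint for the polarization. It is unimodular, and
positive definite on Hodge classes. For a Hodge class, $Q(\phi,\phi)$ is
the square of the Hodge norm.

Hodge classes on abelian varieties are absolute Hodge classes
\cite[\S2]{Del82}. We use the following consequences.
\begin{enumerate}
\item An automorphism $\sigma$ of $\C$ takes a Hodge class $\phi$ to a
Hodge class $\phi^\sigma$ on the conjugate variety, compatibly with the
de~Rham and \'etale realizations. This preserves integrality and
$Q(\phi,\phi)$. It also preserves stationarity, since the Gauss--Manin
connection is algebraic.
\item Suppose $A\to S$ is defined over $\Qbar$, and let $Y$ be the
smallest $\Qbar$-subvariety containing $t\in S(\C)$. Then $t$ is Hodge
generic in $Y$. The Hodge classes at $t$ extend to flat Hodge classes,
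defined over $\Qbar$, on a finite \'etale cover of an open subset of $Y$.
\item If an abelian variety and its $15$-torsion points are defined over a
number field $F$, then so are its Hodge classes. Indeed, Galois acts on
the lattice of Hodge classes through a finite group that is trivial
modulo~$3$. In particular, Galois acts on Tate modules through the
Mumford--Tate group. Such a variety is also semistable.
\end{enumerate}
These facts apply to the projector onto $\WW$, which is a flat Hodge class
in $\End(\EE_\Q)$. In particular, if $A\to S$ is defined over $\Qbar$,
then so is the de~Rham realization of $\WW$.

\begin{lemma}\label{lemma:alg}
If $A\to S$ is defined over $\Qbar$, then $\Sigma(\WW)$ lies in the
Zariski closure of its algebraic points.
\end{lemma}

\begin{proof}
Let $t\in\Sigma(\WW)$ and let $Y$ be as in (2). Hodge generic algebraic
points are Zariski dense in $Y$ \cite[Thm.~5.2]{And96}. At such a point
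$s$ in a suitable open subset, the Hodge classes are continuations of
those at $t$. Stationarity of such a continuation is a closed condition
defined over $\Qbar$, so it passes from $t$ to $s$. So does the property
of having an infinite monodromy orbit. Thus $s\in\Sigma(\WW)$.
\end{proof}

\begin{prop}\label{prop:normal}
If Theorem~\ref{thm:hodge} is false, then it has a counterexample with the
following properties.
\begin{enumerate}
\item[(a)] $S$, $A$ and $\WW$ are defined over a number field
$k\subset\C$, as are a principal polarization and a level $15$ structure
on $A$.
\item[(b)] The algebraic monodromy group $G\subset\mathrm{GL}(W_t)$ is
connected and non-trivial. No non-trivial connected normal $\Q$-subgroup of
$G$ fixes a non-zero vector.
\item[(c)] The period map of $\WW$ is an immersion.
\item[(d)] $S$ is the complement of a simple normal crossings divisor in a
smooth projective variety $\bar S$. This variety has a projective model
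$\mathcal X$ over $\OO_k$ on which $A$ extends to a semiabelian scheme.
\end{enumerate}
\end{prop}

\begin{proof}
We first find a counterexample over $\Qbar$. Spread out $A\to S$, so that
$S$ is the fiber over a $\Qbar$-generic point of a smooth morphism
$S_1\to U$ of smooth $\Qbar$-varieties. Apply (2) at a point of $S$ that is
$\Qbar$-generic in $S_1$. After an \'etale base change, it shows that $\WW$
extends to a variation $\WW_1$ on $S_1$.

Let $t\in\Sigma(\WW)$, with $\Qbar$-closure $Y\subset S_1$. The map
$Y\to U$ is smooth at $t$, so $T_tS_1=T_tS+T_tY$. The Hodge classes at $t$
persist along $Y$, so they are stationary on $S_1$. Hence
$\Sigma(\WW)\subset\Sigma(\WW_1)$. No proper $\Qbar$-subvariety of $S_1$
contains $S$, so Lemma~\ref{lemma:alg} shows that $\Sigma(\WW_1)$ is dense.

Now take a counterexample over $\Qbar$ with $\dim S$ minimal. After a cover
and an isogeny, (a) holds and $G$ is connected. The local system $\WW$ is
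semisimple. Its $\Q$-isotypic components $\WW_i$ are sub-variations, and
$\Sigma(\WW)\subset\bigcup\Sigma(\WW_i)$. Replace $\WW$ by a component for
which $\Sigma(\WW_i)$ is dense. It has non-trivial monodromy. The invariants
of a normal $\Q$-subgroup in a $\Q$-irreducible representation are zero or
everything, so (b) holds.

By \cite[Thm.~1.1]{BBT}, the period map is a dominant algebraic map
$f:S\to B$ followed by a closed immersion. The monodromy is torsion free,
so $\WW$ comes from $B$. After shrinking, $B$ and $f$ are smooth, and the
corresponding set $\Sigma$ on $B$ is dense. If $\dim B<\dim S$, choose a
smooth locally closed $\Qbar$-subvariety of $S$ which is \'etale over $B$.
It carries a counterexample of smaller dimension. So $\dim B=\dim S$, and
(c) holds.

Finally, Gabber's lemma \cite[1.6]{Del85} and resolution of the generic
fiber give (d), after a further cover and shrinking. These operations
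preserve (a)--(c).
\end{proof}

Until Theorem~\ref{thm:hodge} is proved, we assume (a)--(d). Outside
Section~\ref{s:arith}, the letter $c$ denotes a positive constant that
depends only on these data and may change from line to line.

\subsection{Behavior at the boundary}\label{ss:boundary}
Let $\omega$ be the bundle of invariant differentials of the semiabelian
scheme on $\mathcal X$. Let $\GG$ be the degree zero part of the graded
bundle $\End(\omega^\vee\oplus\omega)^{\otimes n}$. Over $S$, it is $\Gr^0$
of the de~Rham realization of $\EE$.

Fix a Weil height $h\ge2$ on $\bar S$ attached to an ample bundle. For each
complex embedding of $k$, fix an archimedean Weil function $\lambda\ge1$
for $\bar S\setminus S$. If $t\in S(F)$ with $F$ a number field, then
\begin{equation}\label{eq:lambda}
\sum_{\sigma:F\to\C}\lambda(t^\sigma)\le c\,[F:\Q]\,h(t).
\end{equation}
The stable Faltings height of $A_t$ is at most $c\,h(t)$. We need two
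standard facts about degenerations, which follow from
\cite{CKS}, \cite[Ch.~VI]{FC} and \cite{BKT}.
\begin{enumerate}
\item[(i)] The Hodge metric on $\GG$ agrees with a smooth metric over
$\bar S$ up to a factor $c\lambda^c$.
\item[(ii)] $S(\C)$ is a finite union of simply connected open sets
$\Omega_j$ on which the Hodge filtration, in a flat integral frame, is
definable in $\R_{an,exp}$. The coordinates of a vector in this frame are at
most $c\lambda^c$ times its Hodge norm.
\end{enumerate}

\section{The kernel of the Higgs field}\label{s:kernel}
In this section, we work over $\C$ and show that vectors in the kernel of
$\theta$ cannot move along an algebraic path in flat coordinates, except in
two explicit situations. We then deduce a positivity statement.

\subsection{Two cones}
The group $G$ is semisimple, and its Lie algebra is a subquotient of
$\End(\HH_\Q)$. Each $\Q$-simple ideal $\nn$ of $\Lie G$ is therefore a
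variation of Hodge structure with types among $(-1,1)$, $(0,0)$, $(1,-1)$.
In the total space of $\Gr^0\WW$, define closed algebraic cones
\[\KK=\{(t,w)\mid\theta_tw=0\}\quad\text{and}\quad
\DD=\bigcup_{\nn}\{(t,w)\mid(\Gr^{-1}\nn_t)\,w=0\}.\]
Let $\HL\subset S$ be the set of points that are not Hodge generic for
$\WW$. It is a countable union of proper closed subvarieties \cite{CDK}.

\begin{lemma}\label{lemma:D}
If $\phi\in W_t$ is a non-zero Hodge class, then $(t,\bar\phi)\notin\DD$.
\end{lemma}

\begin{proof}
Suppose that $\nn^{-1,1}\phi=0$. Since $\phi$ is real, it is killed by the
ideal
\[\nn^{-1,1}+[\nn^{-1,1},\nn^{1,-1}]+\nn^{1,-1}\]
of $\nn_\C$. This ideal is not zero. Otherwise $\nn$ would carry a definite
polarization, and monodromy would act on it through a finite group. Since
$\phi$ is rational, the Galois conjugates of the ideal also kill $\phi$.
They span $\nn_\C$, and this contradicts (b).
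\end{proof}

\subsection{Ax--Schanuel}\label{ss:AS}
We use the theorem in the following form; see \cite[Thm.~A]{BCFN} and
\cite[Thm.~1.3]{BT}. Let $Y$ be a smooth connected variety carrying a
polarizable integral variation of Hodge structure, whose algebraic
monodromy group $N$ is connected. Let $\Pi$ be a local flat section of the
frame bundle. Its Zariski closure is an $N$-torsor $P\to Y$. If $U$ is an
irreducible analytic subset of the domain of $\Pi$ which is Zariski dense in
$Y$, then
\begin{equation}\label{eq:AS}
\dim\Pi(U)^{Zar}\ge\dim U+\dim N.
\end{equation}

\begin{prop}\label{prop:arcs}
Let $z\mapsto(t(z),v(z))$ be a holomorphic disk in $\Fil^0\WW$ with
$(t(z),\bar v(z))\in\KK$ and $t(z)$ non-constant. Suppose that, in a flat
frame, $v(z)$ stays in an algebraic set of dimension at most one. Then
either $t(z)\in\HL$ for all $z$, or $(t(z),\bar v(z))\in\DD$ for all $z$.
\end{prop}

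\begin{proof}
Assume that some $t(z)$ is Hodge generic. Let $Y$ be the Zariski closure of
the disk in $\Fil^0\WW$. Replace it by a finite \'etale cover of a smooth
open subset, so that the monodromy group $N$ of $\WW$ on $Y$ is connected.
The group $N$ is non-trivial, by (c) and the theorem of the fixed part. The
generic Mumford--Tate groups on $Y$ and $S$ agree, so $N$ is normal in $G$
by Andr\'e's theorem \cite[Thm.~1]{And92}. Hence $\Lie N$ contains one of the
ideals $\nn$.

Take $\Pi$ and $P$ as in Section~\ref{ss:AS}, with $\Pi$ defined on a ball
$\Omega\subset Y$ centered on the disk. Writing the tautological vector $v$
in a frame defines an $N$-equivariant morphism $e:P\to W_\C$, where $W$ is a
fixed fiber. Put $\delta=e\circ\Pi$. Since $\theta\bar v=0$ on $Y$, we have
\begin{equation}\label{eq:tangent}
d\delta(T_yY)\subset\Fil^0W_y\qquad\text{for all }y\in\Omega.
\end{equation}

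Let $B$ be the Zariski closure of the image of the disk under $\delta$. It
is a point or an irreducible curve. Let $U$ be a component of
$\delta^{-1}(B)$ containing a piece of the disk, and put
$P'=\Pi(U)^{Zar}$. Then $P'$ dominates $Y$, so $NP'$ is dense in $P$.
Therefore the closure $O$ of $e(P)$ is also the closure of $NB$.

The fibers of $e$ have dimension $\dim P-\dim O$ over a dense $N$-stable
open subset of $O$, and this subset meets $B$. It follows that
\[\dim P'\le\dim B+\dim Y+\dim N-\dim O.\]
Comparing with \eqref{eq:AS}, we obtain
\[\dim U-\dim B\le\dim Y-\dim O.\]
At a general point of $U$, the fiber of $\delta$ lies locally in $U$ and has
dimension $\dim U-\dim B$. On the other hand, every fiber of $\delta$ has
dimension at least $\dim Y-r$ at each point, where $r$ is the generic rank
of $\delta$. Thus $r\ge\dim O$.

So for general $y\in\Omega$, the image of $d\delta_y$ is the whole tangent
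space of $O$, which contains $\nn\,\delta(y)$. By \eqref{eq:tangent}, this
gives $(\Gr^{-1}\nn)\,\bar v=0$. This is a Zariski closed condition, so it
holds on the whole disk.
\end{proof}

Let $\PP(\GG)$ be the bundle of lines in $\GG$, and let $L$ be the dual of
its tautological line bundle. The cones $\KK$ and $\DD$ define closed subsets
$\PP\KK$ and $\PP\DD$ of $\PP(\GG)$ over $S$.

\begin{prop}\label{prop:big}
Let $Z\subset\PP(\GG)$ be an irreducible closed subvariety dominating
$\bar S$. Suppose that over $S$ it lies in $\PP\KK$ but not in $\PP\DD$. Then
$L$ is big on $Z$.
\end{prop}

\begin{proof}
Work first on the smooth locus of $Z$ over $S$, and identify $\Gr^0\WW$
with the $(0,0)$ part of the Hodge decomposition. Write the flat connection as
$D'+D''+\theta+\theta^*$, where $D'+D''$ is the Chern connection of the
Hodge metric. Let $v$ be a local holomorphic generator of $L^{-1}$. For a
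tangent vector $\xi$, Griffiths' curvature formula reads
\[\partial_\xi\bar\partial_{\bar\xi}\log\|v\|^2
=\frac{\|\theta_\xi^*v\|^2-\|\theta_\xi v\|^2+\|(D'_\xi v)^\perp\|^2}{\|v\|^2},\]
where $\perp$ denotes the component orthogonal to $v$. Since $\theta v=0$,
the curvature form $\beta$ of $L$ is semi-positive.

Suppose that $\beta$ is degenerate everywhere. On an open set where its rank
is constant, its kernel defines a foliation with complex leaves. Choose a
point of this set which is outside $\PP\DD$ and does not lie over $\HL$.
Choose a disk through this point in its leaf.

On the disk, $\log\|v\|$ is harmonic, so we may rescale $v$ to have
$\|v\|=1$. The formula then gives $D'v=0$ and $\theta^*v=0$, so $v$ is
flat. The disk has non-constant image in $S$, because $\beta$ restricts to
a Fubini--Study form on each fiber of $\PP(\GG)$. This contradicts
Proposition~\ref{prop:arcs}. Hence $\beta$ is positive definite somewhere.

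Now pass to a resolution of $Z$. Away from a divisor, locally given by
$q=0$, the weights $\log\|v\|^2$ are plurisubharmonic. By
Section~\ref{ss:boundary}(i), they are $O(\log\log|q|^{-1})$. Adding
$\epsilon\log|q|$ and using the maximum principle shows that they are
locally bounded above, so they extend as plurisubharmonic functions. Thus
$c_1(L)$ contains a closed positive current whose absolutely continuous part
has positive top self-intersection. By \cite[Thm.~1.2]{Bou}, $L$ is big.
\end{proof}

\section{Hodge classes over number fields}\label{s:arith}
In this section, $A$ is a single principally polarized abelian variety of
dimension $g$ over a number field $F\subset\C$, with $F$-rational
$15$-torsion. Put $H=H_1(A(\C),\Z)$ and $E=\End(H)^{\otimes n}$. Let $M$ be the
Mumford--Tate group, and let $\Theta$ be the maximum of $2$, $[F:\Q]$ and
the stable Faltings height of $A$. Constants $c$ depend only on $g$ and $n$.

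\subsection{Background}\label{ss:background}
We use four known results.
\begin{enumerate}
\item If $A'$ is $F$-isogenous to $A^e$, there is an $F$-isogeny
$A^e\to A'$ of degree at most $\Theta^{c(g,e)}$. This is the isogeny theorem
of Masser and W\"ustholz, in the form \cite[Thm.~1.4]{GR}.
\item The discriminant of $R=\End(A)$ for the form $\tr_H(xy)$ has absolute
value at most $\Theta^c$ \cite{MW,GR}.
\item For fixed $g$, the groups $M_{\Qbar}$ fall into finitely many
conjugacy classes in $\mathrm{GL}_{2g}$. Indeed, a maximal torus is generated
by cocharacters with weights $0$ and $1$, and the roots are differences of
weights. So there are finitely many possible root data and characters.
\item There is an integer $e=e(g)$ with the following property. Any compact
subgroup of $M(\Q_\ell)$ lies in a hyperspecial subgroup of $M(K)$, for some
extension $K/\Q_\ell$ of degree $e$ that splits $M$. Indeed, over a splitting
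field the subgroup fixes the barycenter of a facet of the building. This
point becomes hyperspecial after a ramified extension of bounded degree;
compare \cite[Lemma~2.4]{Lar}.
\end{enumerate}

\begin{prop}\label{prop:small}
The Hodge classes in $E_\Q$ are spanned by integral Hodge classes $\phi$ with
$Q(\phi,\phi)\le\Theta^c$.
\end{prop}

\begin{proof}
Let $\pi$ be the $M$-equivariant projector of $E_\Q$ onto the Hodge classes.
It is orthogonal for $Q$. Since $Q$ is unimodular, $\pi(E)$ is the dual of
the lattice $\Lambda$ of integral Hodge classes. If $m\pi(E)\subset E$, then
$\Lambda$ has discriminant at most $m^{\operatorname{rank}\Lambda}$. Its
non-zero vectors have length at least $1$. By Minkowski's second theorem, it
therefore suffices to find such an $m$ with $m\le\Theta^c$.

For each class in (3), fix a split model of the group over $\Z$ and a stable
lattice that is a sum of lattices in irreducible representations. Let $m_0$
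be a common denominator for the projectors onto invariants in the
$n$-th tensor powers of the endomorphisms of these lattices.

Let $\ell$ divide the denominator of $\pi$, and apply (4) to the image of
Galois. Let $\OO$ be the ring of integers of $K$, and put $T=H\otimes\OO$.
Write
\[H\otimes K=\bigoplus V_i\otimes U_i,\]
where the $V_i$ are distinct absolutely irreducible representations of $M_K$
and the $U_i$ are multiplicity spaces. The chosen models give lattices
$T_i'\subset V_i$ with two properties. They are Galois stable. Moreover,
$m_0\pi$ preserves $\End(T^*)^{\otimes n}$ for every lattice of the form
\begin{equation}\label{eq:lattice}
T^*=\bigoplus T_i'\otimes U_i^*,\qquad U_i^*\subset U_i\text{ a lattice}.
\end{equation}
(The choice of the $U_i^*$ is immaterial, as $\pi$ commutes with the
centralizer of $M$.) Fix one such lattice $T'$. We will show that $T$ is
close to a lattice of the form \eqref{eq:lattice}.

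As a Galois module, $T'$ is a lattice in $(H\otimes\Q_\ell)^e$. There is a
variety $A'$ isogenous to $A^e$ which has these Tate modules at all the
primes $\ell$ under consideration. By (1), there are an integer
$a\le\Theta^c$, independent of $\ell$, and elements
$u_1,\dots,u_e\in R\otimes K$ such that
\[aT'\subset\sum u_j(T)\subset T'.\]

Let $b$ be the absolute value of the discriminant in (2). Let $R'$ be a
maximal order of $R\otimes K=\prod\End(U_i)$ containing $R\otimes\OO$. It lies
in the trace dual of $R\otimes\OO$, so $T''=R'T$ satisfies
$bT''\subset T\subset T''$. We have $R'=\prod\End(U_i^\circ)$ for some lattices
$U_i^\circ$, and hence $T''=\bigoplus T_i''\otimes U_i^\circ$. Also
\[aT'\subset\sum u_j(T'')\subset b^{-1}T'.\]
Project this onto one summand $V_i$, chosen compatibly with $T'$. The $u_j$
act only on the multiplicity spaces, so the middle term maps onto
$\mu_iT_i''$ for some $\mu_i\in K^\times$. Thus
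$aT_i'\subset\mu_iT_i''\subset b^{-1}T_i'$.

The lattice $T^*=\bigoplus T_i'\otimes(b\mu_i)^{-1}U_i^\circ$ has the form
\eqref{eq:lattice} and satisfies
\[ab^2T^*\subset T\subset T^*.\]
It follows that $m_0(ab^2)^{2n}\pi$ preserves $E\otimes\OO$. This holds for
every relevant $\ell$, so we may take $m=m_0(ab^2)^{2n}$.
\end{proof}

\subsection{Norms at finite places}
Let $\omega$ now be the module of invariant differentials on the N\'eron model
of $A$. The degree zero part of $\End(\omega^\vee\oplus\omega)^{\otimes n}$ is an
$\OO_F$-lattice in $\Gr^0$ of the de~Rham realization of $E$. For a place
$v\mid p$, it defines a norm $\|\cdot\|_v$, normalized by $|p|_v=1/p$.

\begin{prop}\label{prop:finite}
For every non-zero integral Hodge class $\phi\in E$,
\[\sum_{v\nmid\infty}\frac{[F_v:\Q_p]}{[F:\Q]}\log\|\bar\phi\|_v
\le c\log\left(2[F:\Q]\right).\]
\end{prop}

\begin{proof}
Fix $v\mid p$ and embed $F_v$ in $\C_p$. Using the polarization, the
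Hodge--Tate map is
\[\alpha:T_pA\otimes\OO_{\C_p}\to\omega\otimes\OO_{\C_p}.\]
For a $p$-divisible group over $\OO_{\C_p}$, Fargues proved that the cokernel
of the Hodge--Tate map is killed by $p^{1/(p-1)}$ if $p$ is odd, and by $4$ if
$p=2$; see \cite[Ch.~II]{Far} and \cite[\S1]{PS}.

The same bound holds for $\alpha$. To see this, let $\mathcal P$ be the
$p$-divisible group of the formal completion of the connected N\'eron model
along its special fiber. Its module of differentials is $\omega$. The map
$\alpha$ is the composite of the surjection from $T_pA$ to the Tate module of
the dual of $\mathcal P$ with the Hodge--Tate map of that dual. So the image
$\omega'$ of $\alpha$ contains $p^{2/(p-1)}\omega$.

The kernel of $\alpha$ is Lagrangian for the Weil pairing. Hence the graded
module of $T_pA\otimes\OO_{\C_p}$ for the Hodge--Tate filtration is
$\omega'^\vee\oplus\omega'$. Tate twists and scalar normalizations of the two
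summands cancel in degree zero, so we may ignore them.

By the theorem of Blasius and Wintenberger \cite[Thm.~0.3]{Bla}, the $p$-adic
comparison isomorphism takes the \'etale component of $\phi$ to its de~Rham
component. So the \'etale component lies in the degree zero step of the
Hodge--Tate filtration, and its graded class is $\bar\phi$. Since it is
integral, $\bar\phi$ lies in $\End(\omega'^\vee\oplus\omega')^{\otimes n}$.
Therefore
\[\|\bar\phi\|_v\le p^{4n/(p-1)}.\]

Now $\bar\phi$ is defined over $F$, so $\|\bar\phi\|_v$ is an integral power of
$p^{1/e_v}$, where $e_v\le[F:\Q]$ is the ramification index. If
$p-1>4n[F:\Q]$, this forces $\|\bar\phi\|_v\le1$. The remaining primes
contribute at most $\sum 4n\log p/(p-1)$, and Mertens' estimate finishes the
proof.
\end{proof}

\section{Heights of stationary classes}\label{s:heights}
We return to the family $A\to S$. For $t\in S(\Qbar)$, write $D(t)=[k(t):k]$.
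The next result applies to any single stationary class.

\begin{prop}\label{prop:height}
There are a proper closed subset $S'\subset S$ and a constant $c$ with the
following property. If $t\in S(\Qbar)\setminus S'$ and $\phi\in W_t$ is a
non-zero integral stationary Hodge class, then
\[h(t)\le c\log\left(2D(t)\,Q(\phi,\phi)\right).\]
\end{prop}

\begin{proof}
Each such pair $(t,\phi)$, with $t$ unrestricted, defines a point
$z=(t,[\bar\phi])$ of $\PP(\GG)$ over $F=k(t)$. It lies in $\PP\KK$, and it is
outside $\PP\DD$ by Lemma~\ref{lemma:D}.

We compute its height for $L$ using the model $\mathcal X$ and smooth metrics
on $\GG$. The result $h_L(z)$ is the weighted sum of $\log\|\bar\phi\|_v$ over
all places of $F$. The semiabelian scheme on $\mathcal X$ pulls back to the
connected N\'eron model of $A_t$. So Proposition~\ref{prop:finite} bounds the
contribution of the finite places.

At each $\sigma:F\to\C$, the Hodge norm of $\bar\phi^\sigma$ is
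$Q(\phi,\phi)^{1/2}$. The smooth norm exceeds it by a factor of at most
$c\lambda(t^\sigma)^c$. By \eqref{eq:lambda} and concavity of the logarithm,
\begin{equation}\label{eq:upper}
h_L(z)\le\tfrac12\log Q(\phi,\phi)+c\log\left(2D(t)\right)+c\log h(t).
\end{equation}

Let $Z$ be a component of the Zariski closure of the points $z$. If $Z$ does
not dominate $\bar S$, we put its image into $S'$. Otherwise $L$ is big on $Z$,
by Proposition~\ref{prop:big}. Then
\[h(t)\le c\,h_L(z)+c\]
on a dense open subset of $Z$, and \eqref{eq:upper} gives the required bound
there. The points not yet covered have a strictly smaller Zariski closure, and
we repeat the argument with them. The process stops by Noetherian induction.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}
We first count the points that carry a small stationary class. Let $\Sigma(T)$
be the set of $t\in S(\C)$ such that $W_t$ contains a non-zero integral
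stationary Hodge class whose coordinates, in one of the frames of
Section~\ref{ss:boundary}(ii), are at most $T$.

\begin{prop}\label{prop:count}
For each $\epsilon>0$ there are a proper closed subset $S_\epsilon\subset S_\C$
and a constant $c_\epsilon$ such that
$|\Sigma(T)\setminus S_\epsilon|\le c_\epsilon T^\epsilon$ for all $T\ge1$.
\end{prop}

\begin{proof}
It suffices to treat one of the sets $\Omega=\Omega_j$. In its flat frame, the set
\[\left\{(v,t)\in W_\R\times\Omega\ \middle|\ v\in\Fil^0W_t,\
(t,\bar v)\in\KK\setminus\DD\right\}\]
is definable. By Lemma~\ref{lemma:D}, it contains all the pairs to be counted.
Decompose it into cells, with the coordinates of $v$ ordered first. Each cell
$C$ is definably homeomorphic to $C'\times(0,1)^m$ over its projection
$C'\subset W_\R$.

We apply the block version of the Pila--Wilkie theorem
\cite[Thm.~3.6]{Pil} to each $C'$. It gives finitely many definable families of
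subsets $B\subset C'$, called blocks. Each block is a connected open subset of
a semialgebraic manifold. The rational points of $C'$ of height at most $T$ lie
in $O(T^\epsilon)$ blocks.

For a block $B\subset C'$, let $C_B$ be the part of $C$ over $B$. Let
$J\subset\Omega$ be the union of the projections of those $C_B$ whose projection
has more than one point. The set $J$ is definable. Each pair $(C,B)$ contributes
at most one point outside $J$, so it suffices to show that $J$ is not Zariski
dense.

Let $t_0\in J$. In some $C_B$, a point over $t_0$ can be joined to a point over a
different element of $\Omega$ by a definable path $(v(s),t(s))$ whose first
component is semialgebraic. Discarding an initial segment, we may assume that
$t(0)=t_0$, and that on an interval $(0,\eta)$ the path is real analytic and
$t(s)$ is not constant.

Complexify the path near a point of $(0,\eta)$. The resulting disk satisfies the
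hypotheses of Proposition~\ref{prop:arcs}, and it does not lie over $\DD$. Its
image in $S$ therefore lies in $\HL$. By Baire's theorem it lies in one of the
closed subvarieties that make up $\HL$. By analytic continuation and continuity,
so does $t_0$.

Thus $J\subset\HL$. But $J$ is a finite union of connected real analytic
manifolds. By the same argument, each of these lies in a single proper closed
subvariety.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
Take a counterexample as in Proposition~\ref{prop:normal}. By
Lemma~\ref{lemma:alg}, the algebraic points of $\Sigma(\WW)$ are Zariski dense.
Let $t$ be one of them outside $S'$, and put $D=D(t)$.

The space $W_t$ contains a non-zero Hodge class. Apply
Proposition~\ref{prop:small}, and then a fixed integral multiple of the projector
onto $\WW$. We obtain a non-zero integral Hodge class $\phi\in W_t$ with
\[Q(\phi,\phi)\le\left(Dh(t)\right)^c.\]
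This class is stationary, because $t\in\Sigma(\WW)$.
Proposition~\ref{prop:height} gives $h(t)\le c\log(Dh(t))$, and so
\begin{equation}\label{eq:final}
h(t)\le c\log(2D)\quad\text{and}\quad Q(\phi,\phi)\le(2D)^c.
\end{equation}

Each of the $D$ conjugates $t^\sigma$ over $k$ carries the integral stationary
class $\phi^\sigma$, which has the same norm as $\phi$. By \eqref{eq:lambda},
\eqref{eq:final} and Section~\ref{ss:boundary}(ii), all the conjugates lie in
$\Sigma((2D)^{c_1})$ for a constant $c_1$.

Take $\epsilon=1/(2c_1)$. The algebraic points of $S_\epsilon$ lie in a proper
closed subset $S''$ defined over $k$. If $t\notin S''$, then no conjugate of $t$
lies in $S_\epsilon$. Proposition~\ref{prop:count} then gives
\[D\le c_\epsilon(2D)^{1/2}.\]
So $D$ is bounded, and by \eqref{eq:final} so is $h(t)$. By Northcott's theorem,
only finitely many algebraic points of $\Sigma(\WW)$ lie outside $S'\cup S''$.
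This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The subdomains $X_x$ depend only on the adjoint Shimura datum. After passing to a
finite \'etale cover of $\Sh$ and to a component of the preimage of $V$, we may
therefore assume that $X$ comes from a datum of Hodge type. We may also assume
that $\Sh$ carries the associated abelian scheme.

A Mumford--Tate group is reductive and contains the scalars. It is therefore the
stabilizer of its invariants in $\End(H)^{\otimes n}$ for all large $n$. By
Section~\ref{ss:background}(3), one value of $n$ works for all fibers. Take this
$n$, and let $S=V^{sm}$ and $\WW=\EE_\Q$.

Let $t\in V_{tan}$, and let $x$ and $M$ be as in the introduction. Every Hodge class
in $W_t$ is fixed by $M$, so it remains a Hodge class along $X_x$. Since
$T_tV\subset T_t\langle t\rangle$, it is stationary on $S$.

Suppose that all these classes were persistent. Then the Hodge structures on the
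branch of $V$ through $x$ would factor through $M$. They form a connected family, so
they would be conjugate under $M(\R)^+$. The branch would then lie in $X_x$, giving
$V\subset\langle t\rangle$, which is false. Hence $V_{tan}\subset\Sigma(\WW)$, and
Theorem~\ref{thm:hodge} applies.
\end{proof}

\section{Examples and applications}\label{s:examples}
We first treat curves, where one can allow tangencies with special subvarieties other
than $\langle t\rangle$. A curve is said to be tangent to a special subvariety if it is
tangent to one of its branches.

\begin{cor}\label{cor:curves}
Let $C\subset\Sh$ be an irreducible curve contained in no proper special subvariety.
Let $C^*$ be the set of smooth points at which $C$ is tangent to a proper special
subvariety. Then all but finitely many points of $C^*$ lie on special subvarieties of
codimension at least two. In particular, $C^*$ is finite if $\dim\Sh=2$, and more
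generally whenever the Zilber--Pink conjecture holds for $C$.
\end{cor}

\begin{proof}
Let $t\in C^*$. The tangent branch comes from a proper special subdomain through $x$,
and this subdomain contains $X_x$. If $X_x$ has codimension one, the two are equal and
$t\in C_{tan}$. That set is finite by Theorem~\ref{thm:main}. When $\dim\Sh=2$, the
remaining points are special. They are finite in number by the Andr\'e--Oort theorem
for Shimura varieties of abelian type \cite{Tsi}.
\end{proof}

The preprint \cite{OAI} proves Zilber--Pink for curves in $\mathcal A_2$ over $\Qbar$.
Together with that result, the corollary shows that a Hodge generic curve over $\Qbar$
in $\mathcal A_2$ (with neat level) is tangent to Humbert surfaces at only finitely many
points.

\subsection{Noether--Lefschetz loci}
Noether--Lefschetz loci are typically dense in the base of a family of K3 surfaces. The
next corollary is a Bertini theorem for all of them at once.

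\begin{cor}\label{cor:K3}
Let $Y\to S$ be a smooth projective family of K3 surfaces over a smooth connected complex
variety, with generic Picard number $\rho$. There is a dense Zariski open subset
$S^\circ\subset S$ with the following properties.
\begin{enumerate}
\item If $t\in S^\circ$ and $\rho(Y_t)>\rho$, then some line bundle on $Y_t$ does not extend
to the first-order neighborhood of $t$.
\item If $t\in S^\circ$ and $\rho(Y_t)=\rho+1$, then the local Noether--Lefschetz scheme of
every non-persistent class is a smooth divisor at $t$.
\end{enumerate}
\end{cor}

\begin{proof}
After a finite \'etale cover, the Kuga--Satake construction \cite{Del72} embeds the primitive
part of $H^2(Y_t,\Q(1))$ in $\End(\HH_\Q)$ for an abelian scheme over $S$. The obstruction to
extending a line bundle with class $\phi$ is $\theta_t\bar\phi$. So (1) is
Theorem~\ref{thm:hodge}.

In the situation of (2), the persistent classes form a hyperplane. By (1), it is the full space
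of stationary classes. The local scheme of any other class $\phi$ is defined by one equation,
whose differential $\theta_t\bar\phi$ is non-zero.
\end{proof}

\begin{rem}
We have not shown that the hypothesis in Theorem~\ref{thm:hodge} can be weakened to the existence
of a single stationary class that is not persistent. Such a statement would contain cases of the
Zilber--Pink conjecture itself. Consider a pencil of K3 surfaces over $\Q$, and a rational point
$t$ with two divisor classes over $\Q$ that are independent modulo persistent classes. The target
of $\theta_t$ is a one-dimensional vector space over $\Q$, so some rational combination of the two
classes is automatically stationary.
\end{rem}

\begin{thebibliography}{CDMZ}
\bibitem[An92]{And92} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[An96]{And96} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).
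\bibitem[As]{Asl} V. Aslanyan, \emph{Weak modular Zilber--Pink with derivatives}, arXiv:1803.05895.
\bibitem[BBT]{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).
\bibitem[BKT]{BKT} B. Bakker, B. Klingler, J. Tsimerman, \emph{Tame topology of arithmetic quotients and algebraicity of Hodge loci}, J. Amer. Math. Soc. 33 (2020).
\bibitem[BT]{BT} B. Bakker, J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.
\bibitem[BCO]{BCO} F. Ballini, L. Capuano, N. Ottolini, \emph{Singular intersections in split semiabelian varieties}, arXiv:2609.35307.
\bibitem[Bl]{Bla} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, Proc. Sympos. Pure Math. 55, Part 2 (1994).
\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.
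\bibitem[Bo]{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).
\bibitem[CDK]{CDK} E. Cattani, P. Deligne, A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).
\bibitem[CKS]{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem[CDMZ]{CDMZ} P. Corvaja, J. Demeio, D. Masser, U. Zannier, \emph{On the torsion values for sections of an elliptic scheme}, J. Reine Angew. Math. 782 (2022).
\bibitem[De72]{Del72} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).
\bibitem[De82]{Del82} P. Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, Springer, 1982.
\bibitem[De85]{Del85} P. Deligne, \emph{Preuve des conjectures de Tate et de Shafarevitch}, S\'em. Bourbaki 616, Ast\'erisque 121--122 (1985).
\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao, P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).
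\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fa]{Far} L. Fargues, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld et applications cohomologiques}, in Progr. Math. 262, Birkh\"auser, 2008.
\bibitem[Ga]{Gao} Z. Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compos. Math. 156 (2020).
\bibitem[GR]{GR} \'E. Gaudron, G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).
\bibitem[Ha]{Hab} P. Habegger, \emph{Weakly bounded height on modular curves}, Acta Math. Vietnam. 35 (2010).
\bibitem[HP]{HP} P. Habegger, J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. 148 (2012).
\bibitem[La]{Lar} M. Larsen, \emph{Maximality of Galois actions for compatible systems}, Duke Math. J. 80 (1995).
\bibitem[MM]{MM} J. March\'e, G. Maurin, \emph{Singular intersections of subgroups and character varieties}, arXiv:1406.2862.
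\bibitem[MW]{MW} D. Masser, G. W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. 215 (1994).
\bibitem[OAI]{OAI} OpenAI, \emph{Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$}, preprint, September 2026, github.com/openai/math.
\bibitem[Ot]{Ott} N. Ottolini, \emph{Singular intersections in families of abelian varieties}, arXiv:2506.15344.
\bibitem[Pi]{Pil} J. Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\C^n$}, Ann. of Math. 173 (2011).
\bibitem[PS]{PS} V. Pilloni, B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'e. 40 (2016).
\bibitem[RY]{RY} R. Richard, A. Yafaev, \emph{Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type}, Publ. Math. IH\'ES (2025).
\bibitem[Sp]{Spe} H. Spence, \emph{A modular Andr\'e--Oort statement with derivatives}, arXiv:1702.08403.
\bibitem[Ts]{Tsi} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. 187 (2018).
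\bibitem[UU]{UU} D. Ulmer, G. Urz\'ua, \emph{Transversality of sections on elliptic surfaces with applications to elliptic divisibility sequences and geometric surfaces}, Selecta Math. 28 (2022).
\bibitem[Zu]{Zuo} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. 4 (2000).
\end{thebibliography}

\end{document}
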